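# Characters of all simple modules in category 𝒪 for quantized Gieseker varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof, Krylov, Losev and Simental computed the characters of the minimally supported simple modules over the quantized Gieseker algebra $\mathcal A_c(n,r)$. We compute the characters of all simple modules in category $\mathcal O$, for every rational parameter and every chamber. If $c\ge0$ has denominator $e$, this category is equivalent to an explicit sum of blocks of a $q$-Schur algebra at a primitive $er$-th root of unity.

## 1. Introduction

### 1.1. Setting

Let $V=\mathbb C^n$, $G=GL(V)$ and $R=\mathfrak{gl}(V)\oplus\operatorname{Hom}(V,\mathbb C^r)$, with coordinates $A_{ab}$ and $x_{a,k}$. The algebra
$$\mathcal A_c=\big(D(R)/D(R)\{\xi_R-c\operatorname{tr}\xi\}\big)^G$$
quantizes the Gieseker variety. The torus $T=\{(q,z_1,\dots,z_r)\}$ has quantum Hamiltonians
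$$\mathsf h_0=\sum_{a,b}A_{ab}\frac{\partial}{\partial A_{ab}}+\frac{n^2}2,\qquad \mathsf h_k=\sum_a x_{a,k}\partial_{a,k}+\frac n2\quad(1\le k\le r).$$
For $\nu=(\kappa;d_1,\dots,d_r)\in\mathbb Z^{r+1}$ put $h_\nu=\kappa\mathsf h_0+\sum d_k\mathsf h_k$. Let $\mathcal O_\nu(c)$ be the category of finitely generated $\mathcal A_c$-modules on which $h_\nu$ acts locally finitely, with real parts of eigenvalues bounded below. The character of a module is $\operatorname{Tr}(q^{\mathsf h_0}\prod z_k^{\mathsf h_k})$.

We assume that
$$\kappa>0,\qquad d_k-d_l\notin\kappa\mathbb Z\ \ (k\neq l),\qquad c\in\mathbb Q,\ \ c>-r.$$
This loses nothing for generic $\nu$. The category depends only on the chamber of $\nu$, and Fourier transform in $A$ changes the sign of $\kappa$. The isomorphism $\mathcal A_c\cong\mathcal A_{-c-r}$ covers $c\le -r$. For $c\notin\mathbb Q$ the category is semisimple [L1].

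The $T$-fixed points of the Gieseker resolution are indexed by $r$-multipartitions $\boldsymbol\lambda$ of $n$. Let $\operatorname{ct}$ denote column minus row. We choose the labels so that at $\boldsymbol\lambda$ the space $V$ has character
$$\mathcal V_{\boldsymbol\lambda}=\sum_k\sum_{\square\in\lambda^{(k)}}z_kq^{-\operatorname{ct}(\square)}.$$
With $\mathcal W=\sum z_k$, the tangent space has character $\mathcal V^*\mathcal W+\mathcal W^*\mathcal V-(1-q)(1-q^{-1})\mathcal V^*\mathcal V$. Put
$$D_c(\boldsymbol\lambda)=(\det\mathcal V_{\boldsymbol\lambda})^{c+r/2}\prod_\alpha\frac{\alpha^{1/2}}{1-\alpha},$$
where $\alpha$ runs over the $nr$ tangent weights that are positive on $\nu$.

Let $L_c(\boldsymbol\lambda)$ and $\Delta_c(\boldsymbol\lambda)$ be the global sections of the simple and standard sheaves labelled by $\boldsymbol\lambda$ (see §2). The nonzero $L_c(\boldsymbol\lambda)$ are exactly the simple objects of $\mathcal O_\nu(c)$. All of them are nonzero when $c\ge0$.

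### 1.2. Previous results

Let $e$ be the denominator of $c$. To my knowledge, the simple characters were known in the following cases.

* **$r=1$.** Here $\mathcal A_c$ is a spherical rational Cherednik algebra, and Rouquier's equivalence with the $q$-Schur algebra applies [R].
* **$e=1$.** Webster [W1] identified integral categories $\mathcal O$ for cyclic quiver varieties with blocks of Cherednik categories $\mathcal O$.
* **$e\ge n$.** Losev [L1] proved semisimplicity for $e>n$ and described the one nontrivial block for $e=n$. The general character problem is listed as unresolved in [L0, §1.2].
* **Minimal support, $e\mid n$.** The main theorem of [EKLS] gives the characters of one family of simple modules, indexed by partitions of $n/e$.

### 1.3. The result

Encode a partition $\Lambda$ by its bead set $\mathsf B(\Lambda)=\{\Lambda_a-a+1:a\ge1\}$. For a multipartition put
$$\mathsf B(\boldsymbol\lambda)=\{k+r(\lambda^{(k)}_a-a):1\le k\le r,\ a\ge1\}.$$
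Extend $d_p$ to all $p\in\mathbb Z$ by $d_{p+r}=d_p-\kappa$. There is a unique bijection $\sigma_\nu:\mathbb Z\to\mathbb Z$ such that $d\circ\sigma_\nu^{-1}$ is decreasing and $\sigma_\nu(\mathbb Z_{\le0})=\mathsf B(\rho_\nu)$ for a partition $\rho_\nu$. It commutes with $p\mapsto p+r$, so $\rho_\nu$ is an $r$-core. Define $\Lambda_\nu(\boldsymbol\lambda)$ by
$$\mathsf B(\Lambda_\nu(\boldsymbol\lambda))=\sigma_\nu(\mathsf B(\boldsymbol\lambda)).$$
This is a core-and-quotient bijection onto the partitions of $N=nr+|\rho_\nu|$ with $r$-core $\rho_\nu$.

Let $\mathcal S_\ell(N)$ be the complex $q$-Schur algebra $S(N,N)$ whose Hecke parameter is a primitive $\ell$-th root of unity. Expand its simple modules in Weyl modules:
$$[L(\Lambda)]=\sum_\Xi p_\ell(\Lambda,\Xi)\,[W(\Xi)].$$
The integers $p_\ell(\Lambda,\Xi)$ are known. They are given by parabolic affine Kazhdan–Lusztig polynomials, or equivalently by the Leclerc–Thibon canonical bases [VV].

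**Theorem 1.** *Let $n\ge1$ and $r\ge2$. Let $c>-r$ be rational with denominator $e\ge1$, and put $\ell=er$.*

**(a)** *For every multipartition $\boldsymbol\lambda$,*
$$\boxed{\ \operatorname{ch}L_c(\boldsymbol\lambda)=\sum_{\boldsymbol\mu}p_{\ell}\big(\Lambda_\nu(\boldsymbol\lambda),\Lambda_\nu(\boldsymbol\mu)\big)\,D_c(\boldsymbol\mu).\ }$$

**(b)** *If $c\ge0$, then $\mathcal O_\nu(c)$ is equivalent to the sum of the blocks of $\mathcal S_\ell(N)$-mod whose partitions have $r$-core $\rho_\nu$. The equivalence sends $\Delta_c(\boldsymbol\lambda)$ to $W(\Lambda_\nu(\boldsymbol\lambda))$ and $L_c(\boldsymbol\lambda)$ to $L(\Lambda_\nu(\boldsymbol\lambda))$.*

Part (a) removes both the minimal support hypothesis and the condition $e\mid n$ of [EKLS]. The $q$-Schur algebra is Koszul [SVV] and its blocks are given by $\ell$-cores, so part (b) has the following consequence.

**Corollary 2.** *For $c\ge0$ the category $\mathcal O_\nu(c)$ is Koszul. Two labels $\boldsymbol\lambda,\boldsymbol\mu$ lie in the same block if and only if $\lambda^{(k)}$ and $\mu^{(k)}$ have the same $e$-core for every $k$.*

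**Examples.** Take $r=e=2$, so that $\ell=4$.

1. Let $n=2$ and $\kappa<d_1-d_2<2\kappa$. The labels $(\varnothing|2),(\varnothing|1^2),(2|\varnothing),(1^2|\varnothing)$ go to $(5),(3,2),(2,2,1),(1^5)$. At $c=\frac12$ the alternating sum of their $D_c$ is $z_1z_2(z_1+z_2)q^{1/2}/(1-q)$. This is the character of $\mathbb C[x]$ tensored with the two-dimensional module of [EKLS].
2. Let $n=4$ and $0<d_1-d_2<\kappa$. Then $\Lambda_\nu(1|3)=(6,2)$. By Steinberg's tensor product theorem, $L(6,2)$ has character $s_{(2,2)}\cdot\sum_i X_i^4$. Hence
$$\operatorname{ch}L_c(1|3)=D_c(1|3)-D_c(3|1)+D_c(1|1^3)-D_c(1^3|1).$$

**Method.** In §3 we identify $\mathcal A_c$, for all but finitely many $c$, with the Coulomb branch algebra of a cyclic quiver with $r$ vertices. The classical counterpart is due to Nakajima and Takayama [NT]. Weight modules over this algebra, and over the Cherednik algebra with parameter $c/r$, are then governed by the same cyclic quiver with $er$ vertices (§4). This use of a covering quiver follows [W2, KWWY]. Reflection equivalences (§5) handle the choice of chamber, and a deformation in $c$ identifies the labels (§6).

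## 2. Standard facts about category 𝒪

Let $\mathcal A$ be the version of $\mathcal A_c$ over $\mathbb C[\mathbf c]$, graded by $\operatorname{ad}h_\nu$. We use the Gieseker resolution with the positive stability condition of [EKLS].

**(F1)** The sheaf version of category $\mathcal O$ is a highest weight category indexed by the fixed points. Tensoring with quantized line bundles gives label-preserving equivalences from parameter $c$ to $c+1$ [BLPW, L2]. For $c>-r$, higher cohomology vanishes and global sections is a quotient functor onto $\mathcal O_\nu(c)$. For $c\ge0$ it is an equivalence [L1, Theorem 1.1 and Proposition 5.1], [EKLS, §3].

**(F2)** Near a fixed point $\boldsymbol\lambda$, the quantization is the formal Weyl algebra of the tangent space. The vacuum vector of its lowest weight Fock module defines a filtered homomorphism $\psi_{\boldsymbol\lambda}:\mathcal A^{\le0}\to\mathbb C[\mathbf c]$. If $\mathbf c$ is given Bernstein degree 2, then $\operatorname{gr}\psi_{\boldsymbol\lambda}$ is evaluation at the corresponding fixed point of the deformed Gieseker variety. Put
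$$\Delta(\boldsymbol\lambda)=\mathcal A\otimes_{\mathcal A^{\le0}}\mathbb C[\mathbf c].$$
Its graded pieces are finite over $\mathbb C[\mathbf c]$. For $c\gg0$ in a fixed class modulo $\mathbb Z$, its specialization is $\Delta_c(\boldsymbol\lambda)$ and has the character of the Fock module [BLPW, §§5–6], [L2, §5].

This character is $D_c(\boldsymbol\lambda)$. Indeed, locally $\mathsf h_k$ is a symmetrized quadratic Hamiltonian plus an affine function $a_k(\mathbf c)$. The slope of $a_k$ is given by the classical moment map, so it is the corresponding exponent in $\det\mathcal V_{\boldsymbol\lambda}$. Also, $a_k$ is the average of the vacuum eigenvalues for $\nu$ and $-\nu$.

Now consider the anti-automorphism of $D(R)$ that multiplies all linear generators by $\sqrt{-1}$. It preserves the fixed point, exchanges the two vacua, negates $\mathsf h_k$, and sends $\mathbf c$ to $-\mathbf c-r$. Hence $a_k(-r/2)=0$, which gives the stated character.

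## 3. A Coulomb branch presentation

### 3.1. Coulomb branch algebras

Let $s\ge1$, $v\in\mathbb N^{\mathbb Z/s}$ and $\dim V_k=v_k$. Let $\chi$ be the standard character of $\mathbb C^\times$, and put
$$\tilde G_v=\prod_kGL(V_k)\times\mathbb C^\times,\qquad \mathbf N_v=\bigoplus_k\operatorname{Hom}(V_k,V_{k+1}\otimes\chi)\oplus V_0 .$$
To the weights of $\mathbf N_v$ attach the affine functions
$$\phi=w_{k+1,b}-w_{k,a}+\mathbf t+\tfrac12,\qquad \phi=w_{0,a}+\tfrac12 .$$
We call $k$ the colour of the index $(k,a)$. Let $\Gamma$ be the algebra of polynomials in $\mathbf t$ and $w$ that are symmetric in each colour.

We write difference operators by their action on symbols $|w\rangle$. For $\mathbf p\le v$ and a polynomial $f$ over $\mathbb C[\mathbf t]$, symmetric in each colour, put
$$\mathsf M^\pm_{\mathbf p}[f]\,|w\rangle=\sum_I f(w_I)\,\frac{\prod_{\phi:\ \phi(w\pm\varepsilon_I)=\phi(w)-1}\big(\phi(w)-\frac12\big)}{\prod_{x\in I,\ x'\notin I\text{ of the same colour}}(w_x-w_{x'})}\ |w\pm\varepsilon_I\rangle .$$
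Here $I$ runs over sets containing $p_k$ indices of colour $k$, and $\varepsilon_I$ is the indicator vector of $I$.

These operators and $\Gamma$ generate the quantized Coulomb branch algebra $\mathcal Y_s(v)$ at $\hbar=1$ [BFN, Appendix A], [We]. Our operators are the transposes of those in [BFN]. This is immaterial, since the results we cite are stable under passing to the opposite algebra.

Reversing an arrow, including the framing arrow, replaces its functions $\phi$ by $-\phi$. Up to signs, this conjugates the generators by the product of the Euler gamma functions of the $\phi+\frac12$. Thus the pair $\Gamma\subset\mathcal Y_s(v)$ is independent of orientation.

From now on $r\ge2$ and $\mathcal Y=\mathcal Y_r(n,\dots,n)$. Let $\Bbbk$ be obtained from $\mathbb C[\mathbf t]$ by inverting $a\mathbf t-b(\mathbf t+1)$ for all $a,b\in\mathbb N$ with $0<a+b\le nr$.

**Lemma 3.** *Over $\Bbbk$, the algebra $\mathcal Y$ is generated by $\Gamma$ and the $\mathsf M^\pm_{\mathbf p}[1]$ with $|\mathbf p|=1$.*

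Weekes [We] proved the analogous statement for simple quivers without the parameter $\mathbf t$.

*Proof.* Let $\mathfrak I_{\mathbf p}$ be the set of $f$ for which $\mathsf M^+_{\mathbf p}[f]$ lies in the subalgebra generated by these elements. Taking the commutator with $\sum_ag(w_{k,a})$ multiplies $f$ by $\sum_{x\in I_k}(g(w_x+1)-g(w_x))$, where $I_k$ is the part of $I$ of colour $k$. All power sums arise in this way, so $\mathfrak I_{\mathbf p}$ is an ideal. We show that $\mathfrak I_{\mathbf p}=(1)$ by induction on $|\mathbf p|$.

Let $|\mathbf p|\ge2$ and $p_k>0$. Compose an operator raising one index $x$ of colour $k$ with an operator raising a set $I'$ of size $\mathbf p-\varepsilon_k$. By induction and linearity, we may insert the polynomial
$$h(w_x)\prod_{a\in I'_k}(w'_a-w_x-1),\qquad w'=w+\varepsilon_x,$$
for any $h$. It kills the terms with $x\in I'$. Comparing the remaining terms with $\mathsf M^+_{\mathbf p}$ gives
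$$\sum_{x\in I_k}\frac{h(w_x)Q_k(w_x)}{\prod_{a\in I_k\setminus x}(w_x-w_a)}\in\mathfrak I_{\mathbf p},\qquad Q_k(z)=\prod_{b\in I_{k+1}}(w_b-z+\mathbf t)\prod_{a\in I_{k-1}}(z+1-w_a+\mathbf t).$$

This sum is the coefficient of $z^{p_k-1}$ in the remainder of $hQ_k$ modulo $\prod_{x\in I_k}(z-w_x)$. At a common zero of $\mathfrak I_{\mathbf p}$, that product therefore divides $Q_k$. So for every coordinate $w_x$, some coordinate equals $w_x-t$ or $w_x+t+1$. Following these steps until they cycle gives $at=b(t+1)$ with $0<a+b\le nr$, which is excluded. The Nullstellensatz gives $\mathfrak I_{\mathbf p}=(1)$.

For $\mathsf M^-$ the argument is the same. The framing factors cancel in the comparison, and the steps are $+t$ and $-t-1$. ∎

### 3.2. The isomorphism

Put $B_{ab}=\partial/\partial A_{ba}$. For a matrix $C$ put $J_{kl}(C)=\sum_{a,b}C_{ab}x_{a,k}\partial_{b,l}$. Define
$$E_k=J_{k,k+1}(1),\quad F_k=J_{k+1,k}(1)\quad(0<k<r),\qquad E_0=J_{r1}(A),\quad F_0=J_{1r}(B).$$
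For $0\le k<r$ define $\pi_k:U(\mathfrak{gl}_n)\to D(R)$ by
$$\pi_k(e_{ab})=\sum_jA_{ja}B_{bj}+\sum_{l\le k}x_{a,l}\partial_{b,l}.$$
Identify the centre of $U(\mathfrak{gl}_n)$ with the symmetric polynomials in $y_a=\mu_a+n-a$, where $\mu$ is the highest weight. We write its image under $\pi_k$ in $\mathcal A$ as the symmetric polynomials in variables $y_{k,a}$.

**Lemma 4.** *These central images, the $E_k$ and $F_k$, $\operatorname{tr}A$ and $\operatorname{tr}B$ generate $\mathcal A$ over $\mathbb C[\mathbf c]$.*

*Proof.* Give $\mathbf c$ degree 0. The associated graded of the subalgebra they generate is a Poisson subalgebra containing $\operatorname{tr}(BA)^2$. Up to nonzero scalars,
$$\{\operatorname{tr}(BA)^2,\operatorname{tr}A\}=\operatorname{tr}A^2B,\qquad\{\operatorname{tr}A^2B,\operatorname{tr}A^p\}=\operatorname{tr}A^{p+1}.$$
So it contains all $\operatorname{tr}A^p$, and likewise $\operatorname{tr}B^2$. It is therefore stable under the action of $SL_2$ on $(A,B)$.

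The Lie algebra $\mathfrak{sl}_r[z]$ is generated by $\mathfrak{sl}_r$ and $ze_{r1}$, so the subalgebra contains the traceless part of the matrix $J(A^p)$. Thus, for every linear combination $C$ of $A$ and $B$, it contains $\operatorname{tr}C^p$ and the traceless part of $J(C^p)$. The trace of $J(C^p)$ is $\operatorname{tr}(C^p[A,B])=0$ by the moment map equation.

By classical invariant theory, the invariants are generated by $\operatorname{tr}u$ and $J_{kl}(u)$ for words $u$ in $A,B$. By the moment map equation, exchanging adjacent letters of $u$ changes these by polynomials in the $J_{kl}$ of shorter words. So symmetrized words suffice, and these are spanned by the $C^p$. ∎

**Theorem 5.** *Put $\mathbf c=r\mathbf t$. There is an isomorphism $\mathcal A\otimes\Bbbk\cong\mathcal Y\otimes\Bbbk$ under which $y_{k,a}=w_{k,a}+k\mathbf t$.*

*Proof.* **Step 1: a family of modules.** We use traces of intertwiners, as in Etingof–Kirillov [EK]. Let $S=\operatorname{Sym}V$ and $m\in\mathbb N$. The algebra $\mathcal A_m$ acts on the space $P_m$ of regular functions $f:G\to S^{\otimes r}$ satisfying $g\cdot f(g^{-1}Ag)=\det(g)^mf(A)$.

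Let $V_\mu$ be the irreducible $G$-module of highest weight $\mu$. Write $\mu\prec\mu'$ if $\mu'_1\ge\mu_1\ge\mu'_2\ge\dots\ge\mu'_n\ge\mu_n$. For such a pair choose a nonzero intertwiner $\Phi_{\mu\mu'}:V_{\mu'}\to V_\mu\otimes S$. It is unique up to a scalar. We make all choices invariant under twisting by $\det$.

By the Peter–Weyl theorem and Pieri's rule, $P_m$ has a basis indexed by patterns
$$\mu^0\prec\mu^1\prec\dots\prec\mu^r=\mu^0+(m,\dots,m).$$
The basis vector is $\operatorname{Tr}_{V_{\mu^0}}(A\circ\Phi)$, where $\Phi$ is the composite of the $r$ intertwiners. The central images act on it through $y_{k,a}=\mu^k_a+n-a$. We extend the pattern to all $k\in\mathbb Z$ by $\mu^{k+r}=\mu^k+(m,\dots,m)$.

**Step 2: local coefficients.** Choose maps $\iota_a:V_{\mu+\varepsilon_a}\to V_\mu\otimes V$ and projections $p_a$ with $\sum\iota_ap_a=1$. Let $\operatorname{mult}:S\otimes V\to S$ be multiplication, and let $\partial:S\to V\otimes S$ be the differential. Define scalars by
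$$\begin{aligned}\operatorname{mult}\circ(\Phi_{\mu\mu'}\otimes1)\circ\iota_b&=\alpha_b(\mu,\mu')\,\Phi_{\mu,\mu'+\varepsilon_b},\\ p_a\circ\partial\circ\Phi_{\mu\mu'}&=\beta_a(\mu,\mu')\,\Phi_{\mu+\varepsilon_a,\mu'},\\ p_a\circ(\Phi_{\mu\mu'}\otimes1)\circ\iota_b&=\tau_{ab}(\mu,\mu')\,\Phi_{\mu+\varepsilon_a,\mu'+\varepsilon_b}.\end{aligned}$$
Inserting $\sum\iota_ap_a=1$ gives the following.

* $E_k$ is a sum over $a$ of operators raising $\mu^k_a$, with coefficient $\alpha_a(\mu^{k-1},\mu^k)\,\beta_a(\mu^k,\mu^{k+1})$.
* $\operatorname{tr}A$ is a sum over $(a_k)_{k\in\mathbb Z/r}$ of operators raising every $\mu^k_{a_k}$, with coefficient $\prod_k\tau_{a_ka_{k+1}}(\mu^k,\mu^{k+1})$.

For $E_0$ and $\operatorname{tr}A$, one first writes the result as a trace over $V_{\mu^0}\otimes V$.

Let $\Omega=\sum e_{ij}\otimes e_{ji}$. On $S\otimes V$, differentiating and then multiplying by the original factor $V$ gives $\Omega$. The opposite order gives $\Omega+1$. Moreover $\Omega_{S,V}=\Omega_{V_\mu\otimes S,V}-\Omega_{V_\mu,V}$, and $\Omega$ acts on $V_{\mu+\varepsilon_a}\subset V_\mu\otimes V$ by $\mu_a-a+1$. Hence
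$$\begin{aligned}\alpha_b(\mu+\varepsilon_a,\mu')\,\beta_a(\mu,\mu')&=(y'_b-y_a)\,\tau_{ab}(\mu,\mu'),\\ \beta_a(\mu,\mu'+\varepsilon_b)\,\alpha_b(\mu,\mu')&=(y'_b-y_a+1)\,\tau_{ab}(\mu,\mu').\end{aligned}\tag{1}$$

Replace $V$ by $V^*$, using the contraction $S\otimes V^*\to S$ and the map $s\mapsto\sum e_j^*\otimes x_js$. This describes in the same way the lowering operators $F_k$ $(k\ne0)$, $F_0^\circ=J_{1r}(A^{-1})$ and $\operatorname{tr}A^{-1}$. In the analogue of (1), the factor is $y'_b-y_a$ if $\mu'$ is lowered first, and $y'_b-y_a+1$ otherwise.

Finally, $B_{jk}=\sum_i(A^{-1})_{ik}\pi_0(e_{ij})$. So $F_0$ and $\operatorname{tr}B$ are obtained from $F_0^\circ$ and $\operatorname{tr}A^{-1}$ by inserting $-\Omega$ in the trace over $V_{\mu^0}\otimes V^*$. This multiplies each term that lowers $\mu^0_a$ by $y_{0,a}$.

**Step 3: rescaling.** Consider a box of patterns, meaning a product of integer intervals in the $nr$ coordinates, on which all interlacing inequalities hold with slack at least 2. We claim that the basis can be rescaled on this box so that the raising and lowering coefficients, with $F_0^\circ$ in place of $F_0$, become
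$$\frac{\prod_b(y_{k+1,b}-y_{k,a})}{\prod_{b\neq a}(y_{k,b}-y_{k,a})}\qquad\text{and}\qquad\frac{\prod_b(y_{k,a}-y_{k-1,b})}{\prod_{b\ne a}(y_{k,a}-y_{k,b})}.\tag{2}$$

First fix $k$ and vary only $\mu^k$. By Step 2, the coefficients are those of $\mathfrak{gl}_2$ acting on $\operatorname{Hom}_G(V_{\mu^{k+1}},V_{\mu^{k-1}}\otimes S\otimes S)$. After a twist by $\det$, Howe duality identifies $\mu^{k-1},\mu^k,\mu^{k+1}$, padded by zeros, with rows $n,n+1,n+2$ of a Gelfand–Tsetlin pattern. The Gelfand–Tsetlin formulas [M, Theorem 2.3] give (2), with extra factors $y_{k,a}+2$ and $(y_{k,a}+1)^{-1}$ respectively. Rescaling by $\prod_a(y_{k,a}+1)!$ removes these factors.

Now attach to each raising step in the box the ratio of its actual coefficient to the coefficient in (2). By the previous paragraph, this ratio is nonzero and the ratio for the reverse step is its inverse. Also, its product around any square in two directions of the same colour is 1.

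For a square in directions of different colours, only intertwiners with both ends moving contribute to the ratio between the two orders. By (1), each contributes $(y'_b-y_a+1)/(y'_b-y_a)$ or its inverse. The coefficients (2) give the same contributions. The ratios therefore form a closed multiplicative 1-cochain on the box. Such a cochain is exact, which proves the claim.

By (1), each coefficient of $\operatorname{tr}A$ is a product of $r$ raising coefficients divided by $r$ linear factors. Substituting (2) gives the coefficient of $\pm\mathsf M^+_{(1,\dots,1)}[1]$. The same argument applies to $\operatorname{tr}B$. So, in the rescaled basis,
$$E_k,\ F_k,\ \operatorname{tr}A,\ \operatorname{tr}B\quad\text{act as}\quad \pm\mathsf M^+_{\varepsilon_k}[1],\ \ \mathsf M^-_{\varepsilon_k}[1],\ \ \pm\mathsf M^+_{(1,\dots,1)}[1],\ \ \mathsf M^-_{(1,\dots,1)}[1],$$
with signs depending only on $n$ and $r$.

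**Step 4: conclusion.** For any fixed radius, the centres $(m,\mu^0,\dots,\mu^{r-1})$ of such boxes are Zariski dense in $\mathbb C^{1+nr}$. Hence every relation among the generators of Lemma 4 holds among the corresponding difference operators. We obtain a homomorphism $\mathcal A\to\mathcal Y$.

It is surjective over $\Bbbk$ by Lemma 3. It is injective because $\mathcal A$ is free over $\mathbb C[\mathbf c]$ and $\mathcal A_c$ is simple for irrational $c$ [L1, Theorem 1.3]. ∎

Under this isomorphism,
$$h_\nu=\theta(w)+(\text{an affine function of }\mathbf t),\qquad \theta(w)=\sum_{k,a}\theta_kw_{k,a},\quad\theta_k=d_k-d_{k+1}.\tag{3}$$

## 4. Weight modules and the covering quiver

Fix $t\in\mathbb C$. Put $\mathbb O=\mathbb C[[\eta]]$ and $\mathbf t=t+\eta$. A *weight module* over $\mathcal Y_s(v)\otimes\mathbb O$ is a module $X=\bigoplus_\gamma X_\gamma$ in which each $X_\gamma$ is $\Gamma$-stable and finite over $\mathbb O$, and $\Gamma$ acts on $X_\gamma/\eta X_\gamma$ with generalized eigenvalue $w=\gamma$.

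For $\theta\in\mathbb R^{\mathbb Z/s}$, let $\widehat{\mathcal O}_\theta(s,v)$ consist of the weight modules that satisfy the following condition.

> For each $C\in\mathbb R$, only finitely many $\gamma$ have $X_\gamma\ne0$ and $\operatorname{Re}\theta(\gamma)\le C$.

Objects of $\mathcal O_\nu(c)$ have finite-dimensional generalized $h_\nu$-eigenspaces, and there are finitely many simple objects. So when Theorem 5 specializes at $t=c/r$, formula (3) identifies $\mathcal O_\nu(c)$ with the subcategory of $\widehat{\mathcal O}_\theta(r,(n,\dots,n))$ killed by $\eta$.

To a weight $\gamma$ we attach the following data.

* $\tilde G_\gamma\subset\tilde G_v$ is the Levi subgroup whose roots are integral at $\gamma$, and $P_\gamma\subset\tilde G_\gamma$ is the parabolic subgroup whose roots are nonnegative at $\gamma$.
* $\mathbf N_\gamma\subset\mathbf N_v$ is the sum of the weight spaces with $\phi(\gamma)\in\frac12+\mathbb Z$, and $\mathbf N^+_\gamma$ is its part with $\phi(\gamma)>0$.
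* $\mathcal F_\gamma$ is the pushforward of the constant sheaf along $\tilde G_\gamma\times^{P_\gamma}\mathbf N_\gamma^+\to\mathbf N_\gamma$.

The pair $(\tilde G_\gamma,\mathbf N_\gamma)$ is unchanged by integral translations of $\gamma$. We use the following theorem of Webster, who credits the method of proof to Nakajima.

**Theorem W** ([W2, Theorem B and §4]). *Weight modules supported on one orbit of integral translations are equivalent to continuous $\mathbb O$-linear functors $\mathcal F_\gamma\mapsto X_\gamma$ on the category with morphisms $\operatorname{Ext}^*_{\tilde G_\gamma}(\mathcal F_\gamma,\mathcal F_{\gamma'})$, completed in degree. The equivariant Chern roots act as $w-\gamma$, and $c_1(\chi)$ acts as $\eta$.*

The cited result concerns modules killed by a power of $\eta$. We apply it to $X/\eta^jX$ and take the inverse limit in each weight space. Choosing the opposite signs in $P_\gamma$ and $\mathbf N^+_\gamma$ gives an equivalent statement, by reversing all arrows and applying the Chevalley involution.

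**Lemma 6.** *If $X\in\widehat{\mathcal O}_\theta(s,v)$ and $X_\gamma\neq0$, then every $\gamma_{k,a}$ lies in $-jt+\mathbb Z$ for some $j\equiv k\pmod s$.*

*Proof.* Let $I$ be the set of indices for which this fails. Translation by $\varepsilon_I$ changes no root of $\tilde G_\gamma$ and no weight of $\mathbf N_\gamma$. So $\mathcal F_{\gamma+p\varepsilon_I}=\mathcal F_\gamma$, and $X_{\gamma+p\varepsilon_I}\neq0$, for all $p\in\mathbb Z$. If $I\neq\varnothing$, this violates the finiteness condition. ∎

Now let $t=m/\ell$ with $\gcd(m,\ell)=1$ and $\ell\ge2$, and let $s\mid\ell$. In Lemma 6, the coordinate $\gamma_{k,a}$ determines $j$ modulo $\ell$. Recolour the coordinates by these classes. Then $(\tilde G_\gamma,\mathbf N_\gamma)$ is the pair attached to the cyclic quiver with $\ell$ vertices, with the same functions $\phi$. Theorem W therefore gives
$$\widehat{\mathcal O}_\theta(s,\bar v)\simeq\bigoplus_{v\mapsto\bar v}\widehat{\mathcal O}_\theta(\ell,v).\tag{4}$$
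Here $v\in\mathbb N^{\mathbb Z/\ell}$ runs over the vectors that push forward to $\bar v$, and $\theta$ is pulled back to $\mathbb Z/\ell$.

**Lemma 7.** *The category $\widehat{\mathcal O}_\theta(\ell,v)$ is the same for all $\theta$ with every $\theta_i>0$.*

*Proof.* Suppose $X_\gamma\ne0$ and some coordinate of $\gamma$ is less than $-(|v|+1)(|t|+1)$. Then the coordinates, together with $0$, leave a gap of length greater than $|t|+1$ in the negative half-line, with a nonempty set $I$ of coordinates below it. Hence $\mathcal F_{\gamma-p\varepsilon_I}=\mathcal F_\gamma$ for all $p\ge0$, contradicting finiteness.

So all coordinates of all weights of $X$ are bounded below. This implies the finiteness condition for every positive $\theta$. ∎

We denote this category by $\widehat{\mathcal O}_+(\ell,v)$.

The ring $H^*_{\tilde G_v}(\mathrm{pt})$ acts on every object of $\widehat{\mathcal O}_\theta(\ell,v)$ by module endomorphisms. Let $u=(u_j)_{j\in\mathbb Z}$ be a finitely supported vector. We say that $X$ has **type $u$** if, for each $i$, the Chern roots of $V_i$ act as the multiset containing $-j\eta$ with multiplicity $u_j$ for each $j\equiv i\pmod\ell$.

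## 5. Reflection equivalences

Keep $t=m/\ell$ and fix $i\in\mathbb Z/\ell$. Put
$$Z=(V_{i+1}\otimes\chi)\oplus(V_{i-1}\otimes\chi^{-1})\oplus\mathbb C^{\delta_{i0}}.$$
Let $s_iv$ be obtained from $v$ by replacing $v_i$ with $\dim Z-v_i$. Let $s_i\theta$ be obtained by negating $\theta_i$ and adding $\theta_i$ to both neighbouring entries. If $\ell=2$, it is added twice to the single neighbour. Let $s_iu$ be obtained by replacing $u_j$ with $u_{j-1}+u_{j+1}+\delta_{j0}-u_j$ for all $j\equiv i\pmod \ell$.

**Theorem 8.** *Suppose $\theta_i<0$. If $v_i>\dim Z$, then $\widehat{\mathcal O}_\theta(\ell,v)=0$. Otherwise there is an $\mathbb O$-linear equivalence*
$$\widehat{\mathcal O}_\theta(\ell,v)\simeq\widehat{\mathcal O}_{s_i\theta}(\ell,s_iv)$$
*that takes nonzero torsion-free objects of type $u$ to objects of type $s_iu$.*

The underlying geometry is that of the Bernstein–Gelfand–Ponomarev reflection, as used by Lusztig and by Kato [K].

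*Proof.* Orient the quiver so that the representations for $v$ and $s_iv$ are
$$\mathbf N=\mathbf N'\oplus\operatorname{Hom}(V_i,Z),\qquad\mathbf N^\vee=\mathbf N'\oplus\operatorname{Hom}(Z,V_i^\vee).$$
Write $\tilde G_v=H\times GL(V_i)$ and $\gamma=(\gamma',\gamma_i)$. The weight $\gamma'$ gives $Z$ a decreasing filtration, with degrees $\gamma_{i+1,b}+t$ and $\gamma_{i-1,b}-t-1$, and also $-1$ if $i=0$. Likewise $\gamma_i$ filters $V_i$. The condition defining $\mathbf N^+_\gamma$ on $f:V_i\to Z$ is that $f(V_i^{\ge x})\subset Z^{\ge x}$ for all $x$. On the other side, the condition on $g:Z\to V_i^\vee$ is that $g(Z^{\ge x})\subset(V_i^\vee)^{\ge x+1}$.

**Step 1: new generators.** Let $P_Z\subset GL(Z)$ be the stabilizer of the filtration. The orbits of $P_Z\times GL(V_i)$ on $\operatorname{Hom}(V_i,Z)$ are indexed by the sub-multisets $\Sigma$ of the degrees of $Z$ with $|\Sigma|\le v_i$. Here $\Sigma$ lists the degrees of $\operatorname{gr}(\operatorname{im}f)$. The stabilizers are unit groups of algebras, hence connected. Put
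$$\mathcal F_{\gamma',\Sigma}=\operatorname{Ind}_{P_{\gamma'}}^H\big(\mathbb C_{\mathbf N'^+_{\gamma'}}\boxtimes\mathrm{IC}_\Sigma\big).$$

To compute $\mathcal F_\gamma$, push forward first along the flag variety of $V_i$. The decomposition theorem then shows that $\mathcal F_\gamma$ is a finite sum of shifts of the $\mathcal F_{\gamma',\Sigma}$. Two properties of this decomposition are needed.

1. If a term with $|\Sigma|=v_i$ occurs, then $\gamma_i\le\Sigma$ termwise after sorting. Indeed, there is then a filtered injection with image in that orbit.
2. The term $\Sigma$ occurs when $\gamma_i$ consists of $\Sigma$ and $v_i-|\Sigma|$ copies of any sufficiently large degree. Indeed, the image of the first pushforward map is then the closure of the orbit $\Sigma$.

So weight modules are equivalently functors on the Ext-category of the $\mathcal F_{\gamma',\Sigma}$. Since $\theta_i<0$, these two properties show that such a functor $X$ lies in $\widehat{\mathcal O}_\theta(\ell,v)$ if and only if both of the following hold.

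* **(A)** $X(\mathcal F_{\gamma',\Sigma})=0$ whenever $|\Sigma|<v_i$.
* **(B)** For each $C$, only finitely many pairs with $|\Sigma|=v_i$ have $X(\mathcal F_{\gamma',\Sigma})\neq0$ and $\theta(\gamma',\Sigma)\le C$.

In particular, the category is zero if $v_i>\dim Z$. From now on assume $v_i\le\dim Z$.

**Step 2: restriction to injective maps.** We claim that restriction to the open set where $f$ is injective is surjective on Ext groups between our sheaves. We also claim that its kernel consists of the morphisms that factor through sums of shifts of the $\mathcal F_{\gamma',\Sigma}$ with $|\Sigma|<v_i$.

For $p<v_i$, let $\mathbf N_p\subset\mathbf N$ be the locus where $f$ has rank $p$, and let $\iota:\mathbf N_p\hookrightarrow\mathbf N_{\ge p}$ be the closed embedding. Fix $K\subset V_i$ of codimension $p$. A one-parameter subgroup scaling $K$ contracts $\operatorname{Hom}(V_i,Z)$ onto $\operatorname{Hom}(V_i/K,Z)$. So the $*$- and $!$-restrictions of $\mathrm{IC}_\Sigma$ to this subspace are pure [Br]. By equivariance, so are its restrictions to the rank $p$ locus, and these are therefore semisimple.

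Induction commutes with these restrictions. Hence, for any two of our sheaves $\mathcal F$ and $\mathcal F'$, both $\iota^*\mathcal F$ and $\iota^!\mathcal F'$ are sums of shifts of restrictions of the $\mathcal F_{\gamma',\Sigma}$ with $|\Sigma|=p$.

The stabilizer of $K$ has Levi factor $GL(K)\times GL(V_i/K)$. The factor $GL(K)$ acts trivially on $\operatorname{Hom}(V_i/K,Z)$ and on these summands. The Künneth formula gives
$$\operatorname{Ext}^*_{\mathbf N_p}(\iota^*\mathcal F,\iota^!\mathcal F')\cong H^*(BGL(K))\otimes E$$
for a graded vector space $E$.

We now use the argument of Atiyah and Bott. Let $\zeta\in H^*_{\tilde G_v}(\mathrm{pt})$ be the class of the closure of $\mathbf N_p$. It restricts to zero on $\mathbf N_{>p}$. On $\mathbf N_p$ it restricts to the Euler class of the normal bundle $\operatorname{Hom}(K,Z/\operatorname{im}f)$. With respect to the degree in the first tensor factor, the leading term of this class is $\pm c_{\rm top}(K)^{\dim Z-p}\otimes1$. So $\zeta$ acts injectively on the displayed space.

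Consider the long exact sequence
$$\operatorname{Ext}^*_{\mathbf N_p}(\iota^*\mathcal F,\iota^!\mathcal F')\to\operatorname{Ext}^*_{\mathbf N_{\ge p}}(\mathcal F,\mathcal F')\to\operatorname{Ext}^*_{\mathbf N_{>p}}(\mathcal F,\mathcal F')\xrightarrow{\ \delta\ }\cdots$$
The class $\zeta$ kills the source of $\delta$ and acts injectively on its target. Thus $\delta=0$. Applying this for every $p$ proves surjectivity.

Suppose that a morphism on $\mathbf N$ vanishes on $\mathbf N_{>p}$. On $\mathbf N_{\ge p}$ it factors through $\iota_*\iota^*\mathcal F$, which is the restriction of a sum of shifts of the $\mathcal F_{\gamma',\Sigma}$ with $|\Sigma|=p$. By surjectivity, both factors lift to $\mathbf N$. Subtracting their composite leaves a morphism that vanishes on $\mathbf N_{\ge p}$. Descending induction on $p$ shows that the kernel is contained in the stated ideal. The reverse inclusion is clear from supports.

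**Step 3: comparison.** The injective locus in $\mathbf N$ and the surjective locus in $\mathbf N^\vee$ give the same quotient stack
$$U=[(\mathbf N'\times\operatorname{Gr}(v_i,Z))/H],$$
by identifying $\operatorname{im}f$ with $\ker g$. By Step 2, the functors satisfying (A) are the functors on the Ext-category of the sheaves $\mathcal F_{\gamma',\Sigma}|_U$.

After transposing $g$ and negating all degrees, Steps 1 and 2 apply to $\mathbf N^\vee$, because $(s_i\theta)_i>0$. They give the same sheaves on $U$. The weight $(\gamma',\Sigma)$ corresponds to $(\gamma',\Sigma^c+1)$, where $\Sigma^c$ is the complement of $\Sigma$ in the degrees of $Z$. The difference
$$(s_i\theta)(\gamma',\Sigma^c+1)-\theta(\gamma',\Sigma)$$
is constant, so the two conditions (B) agree. This gives the equivalence.

Finally, on $U$ there is an exact sequence $0\to V_i\to Z\to V_i^\vee\to0$. Multiplicativity of Chern polynomials gives the statement about types. ∎

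Let $u(\Lambda)_j$ be the number of boxes of content $j$ in $\Lambda$. This vector determines $\Lambda$, and for $u=u(\Lambda)$ we have
$$1_{\mathsf B(\Lambda)}(p)-1_{\mathbb Z_{\le0}}(p)=u_{p-1}-u_p.$$
It follows that **$s_i$ acts on content vectors by exchanging the bead positions $j$ and $j+1$ for all $j\equiv i\pmod\ell$.** If $\theta_j=d_j-d_{j+1}$, then $s_i$ acts on $\theta$ by the same exchange applied to $d$.

## 6. Proof of Theorem 1

### 6.1. Lowest weights

Let $u(\boldsymbol\lambda)$ be the content vector of the partition with bead set $\mathsf B(\boldsymbol\lambda)$.

**Lemma 9.** *The algebra $\Gamma$ acts on the generator of $\Delta(\boldsymbol\lambda)$ through values $w_{k,a}\in-j_{k,a}\mathbf t+\mathbb Z$, with $j_{k,a}\equiv k\pmod r$. Each integer $j$ occurs exactly $u(\boldsymbol\lambda)_j$ times among the $j_{k,a}$.*

*Proof.* At each irrational $t$, the values have this form by Theorem 5 and Lemma 6. There are only countably many choices of the integers involved. So one choice works for infinitely many $t$, and hence identically in $\mathbf t$. By (F2), we may compute the slopes at the classical fixed point.

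Let $x_l$ be the framing row vectors and $\xi_l$ the conjugate column vectors. The moment map equation is $BA-AB+\sum_l\xi_lx_l=c$. At the fixed point, $V=\bigoplus V^{(l)}_j$, where $\dim V_j^{(l)}$ is the number of boxes of content $j$ in $\lambda^{(l)}$. The map $A$ raises $j$ by one, $B$ lowers $j$ by one, and $\xi_lx_l$ is supported on $V_0^{(l)}$.

Fix $l$. Put $n_j=\dim V_j^{(l)}$ and $P_j(z)=\det(z-BA\,|\,V_j^{(l)})$. The nonzero eigenvalues of $BA$ in degree $j$ agree with those of $AB$ in degree $j+1$. Also, $BA=AB+c$ in every degree $j\neq0$. Hence
$$P_j(z)=z^{n_j-n_{j+1}}P_{j+1}(z+c)\quad(j\ge0),\qquad P_j(z)=(z-c)^{n_j-n_{j-1}}P_{j-1}(z-c)\quad(j<0).$$
Iterating and multiplying gives $\prod_jP_j(z)=\prod_j(z+jc)^{n_j}$. So $BA$ and $AB$ both have eigenvalues $-c\operatorname{ct}(\square)$ on $V^{(l)}$, for $\square\in\lambda^{(l)}$.

The classical $y_{k,a}$ are the eigenvalues of $BA+\sum_{l\le k}\xi_lx_l$. On $V^{(l)}$ this operator is $BA$ if $l>k$, and $AB+c$ if $l\le k$. So a box of content $j$ in $\lambda^{(l)}$ contributes $j_{k,a}=rj+k$ if $k<l$, and $j_{k,a}=r(j-1)+k$ if $k\ge l$.

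As $k$ runs from $0$ to $r-1$, these are the integers $l+r(j-1),\dots,l+rj-1$. They are exactly the contents added when a bead moves from $l+r(j-1)$ to $l+rj$, which is the effect of this box on $\mathsf B(\boldsymbol\lambda)$. ∎

### 6.2. The Cherednik algebra

Let $H_t$ be the rational Cherednik algebra of $(S_N,\mathbb C^N)$, with Dunkl operators $D_a=\partial_a-t\sum_{b\ne a}(x_a-x_b)^{-1}(1-s_{ab})$. Let $\mathsf e$ be the symmetrizer. We use the following known results.

* For $t>0$, the algebra $H_t$ is Morita equivalent to $\mathsf eH_t\mathsf e$ [BE, Corollary 4.2].
* There is an isomorphism $\mathcal Y_1(N)\cong\mathsf eH_{\mathbf t}\mathsf e$ [KN]. In our normalization, $\Gamma$ corresponds to the symmetric polynomials in the elements $x_aD_a-\mathbf t\sum_{b<a}s_{ab}$.
* On the standard module $\Delta^H(\Lambda)$, the joint eigenvalues of these elements are the numbers $-\mathbf t\operatorname{ct}(\square)$ for $\square\in\Lambda$, up to order and addition of integers [DO].
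* At a transcendental parameter, category $\mathcal O$ is split semisimple, with the standard modules as its simple objects.
* For $t>0$ with denominator $\ell\ge2$, category $\mathcal O(H_t)$ is equivalent to $\mathcal S_\ell(N)$-mod, with $\Delta^H(\Lambda)\mapsto W(\Lambda)$ [R, Theorem 6.11]. For $\ell=2$ see [RSVV, L3]. Here $\Delta^H((N))$ is the polynomial representation.

By (4) with $s=1$, the categories $\widehat{\mathcal O}_+(\ell,v)$ with $|v|=N$ are direct summands of the deformed category $\mathcal O$ of $\mathsf eH_{t+\eta}\mathsf e$. The summand indexed by $v$ contains the standard modules of the partitions having $v_i$ boxes of residue $i$ modulo $\ell$.

### 6.3. Proof of part (b)

By (F1), we may add any nonnegative integer to $c$. By the Chinese remainder theorem, we can therefore assume that $c=m/e$ is arbitrarily large and $\gcd(m,\ell)=1$. Put $t=c/r=m/\ell$.

For large $c$, both (F2) and Theorem 5 apply at $c$. By generic freeness, we may also assume that every $\widehat\Delta(\boldsymbol\lambda)=\Delta(\boldsymbol\lambda)\otimes\mathbb O$ is torsion-free. By Lemma 9, $\widehat\Delta(\boldsymbol\lambda)$ has type $u(\boldsymbol\lambda)$.

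Decompose the deformed category by (4). Whenever $\theta_i=d_i-d_{i+1}<0$, apply Theorem 8. The sequence $d$ has finitely many inversions modulo translation by $\ell$, and each step removes one. So the process ends with all $\theta_i>0$. The product of the reflections sorts $d$ and takes bead sets of partitions to bead sets of partitions. It therefore equals $\sigma_\nu$.

Each nonzero summand of (4) contains some $\widehat\Delta(\boldsymbol\lambda)$. Its final dimension vector is thus the residue vector of $\Lambda_\nu(\boldsymbol\lambda)$, and distinct summands give distinct vectors. The residue vector modulo $\ell$ determines the $r$-core.

By Lemma 7 and §6.2, we obtain an $\mathbb O$-linear equivalence $\Psi$ onto the summand of the deformed Cherednik category formed by the partitions of $N$ with $r$-core $\rho_\nu$. Restricting to objects killed by $\eta$ gives the equivalence of categories in (b). It remains to identify the labels.

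Put $\Lambda=\Lambda_\nu(\boldsymbol\lambda)$ and $X=\Psi\widehat\Delta(\boldsymbol\lambda)$. By Theorem 8, $X$ is torsion-free of type $u(\Lambda)$. The module $X[\eta^{-1}]$ is a direct sum of standard modules, and its type forces all of them to have label $\Lambda$. Clearing denominators gives an embedding
$$\big(\mathsf e\Delta^H_{t+\eta}(\Lambda)\big)^{\oplus k}\hookrightarrow X$$
with torsion cokernel $Q$, for some $k\ge1$.

The Euler eigenspaces of $Q$ are finite-dimensional, and there are only finitely many simple objects. So $Q$ has finite length, and the kernel and cokernel of $\eta$ on $Q$ have the same class in the Grothendieck group. The snake lemma gives
$$[\Psi\Delta_c(\boldsymbol\lambda)]=k\,[W(\Lambda)].$$
Both families of standard classes are $\mathbb Z$-bases, so $k=1$.

Write $\Psi L_c(\boldsymbol\lambda)=L(\pi\Lambda)$, where $\pi$ is a permutation of the labels. This module is a composition factor of $W(\Lambda)$, so $\pi\Lambda\le\Lambda$ in the dominance order for every $\Lambda$. Hence $\pi$ is the identity.

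Finally, a standard object is the largest quotient of the corresponding indecomposable projective whose composition factors all occur in that standard object. So it is determined by its class and its head. Therefore $\Psi\Delta_c(\boldsymbol\lambda)\cong W(\Lambda)$. ∎

### 6.4. Proof of part (a)

By part (b) and §2, the formula holds at $c+k$ for all large integers $k$. We extend it to every integer $k$ with $c+k>-r$.

Let $\mathcal L_k$ be the simple sheaf labelled by $\boldsymbol\lambda$ at parameter $c+k$. For large $k$ it is the localization of a simple weight module. So it has a weakly $T$-equivariant structure and a $T$-stable good filtration.

Translation transports these structures to every $k$, with $\operatorname{gr}\mathcal L_k=\operatorname{gr}\mathcal L_0\otimes\mathcal O(k)$. The action of the $\mathsf h_j$ differs from the derivative of the $T$-action by a character. For a suitable linearization of $\mathcal O(1)$, this character is independent of $k$.

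The sheaves $\operatorname{gr}\mathcal L_k$ are supported on the contracting locus, so their cohomology has finite-dimensional weight spaces. For $c+k>-r$, the higher cohomology of $\mathcal L_k$ vanishes by (F1). Hence $\operatorname{ch}L_{c+k}(\boldsymbol\lambda)$ is a fixed monomial times the equivariant Euler characteristic of $\operatorname{gr}\mathcal L_0\otimes\mathcal O(k)$.

By localization in equivariant $K$-theory, this is a finite sum $\sum_ja_jb_j^k$, where the $b_j$ are distinct monomials and the $a_j$ do not depend on $k$. The right side of (a) at $c+k$ has the same form. Two such sums that agree for all large $k$ agree for all $k$, by the Vandermonde determinant. ∎

## References

* [BE] R. Bezrukavnikov, P. Etingof, *Parabolic induction and restriction functors for rational Cherednik algebras*, Selecta Math. 14 (2009).
* [BFN] A. Braverman, M. Finkelberg, H. Nakajima, *Coulomb branches of 3d N=4 quiver gauge theories and slices in the affine Grassmannian*, arXiv:1604.03625.
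* [BLPW] T. Braden, A. Licata, N. Proudfoot, B. Webster, *Quantizations of conical symplectic resolutions II*, arXiv:1407.0964.
* [Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).
* [DO] C. Dunkl, E. Opdam, *Dunkl operators for complex reflection groups*, Proc. London Math. Soc. 86 (2003).
* [EK] P. Etingof, A. Kirillov Jr., *Macdonald's polynomials and representations of quantum groups*, Math. Res. Lett. 1 (1994).
* [EKLS] P. Etingof, V. Krylov, I. Losev, J. Simental, *Representations with minimal support for quantized Gieseker varieties*, arXiv:2002.06741.
* [K] S. Kato, *Poincaré–Birkhoff–Witt bases and Khovanov–Lauda–Rouquier algebras*, Duke Math. J. 163 (2014).
* [KN] R. Kodera, H. Nakajima, *Quantized Coulomb branches of Jordan quiver gauge theories and cyclotomic rational Cherednik algebras*, arXiv:1608.00875.
* [KWWY] J. Kamnitzer, B. Webster, A. Weekes, O. Yacobi, *Lie algebra actions on module categories for truncated shifted Yangians*, arXiv:2203.12429.
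* [L0] I. Losev, *Etingof conjecture for quantized quiver varieties II: affine quivers*, arXiv:1405.4998.
* [L1] I. Losev, *Representation theory of quantized Gieseker varieties, I*, arXiv:1611.08470.
* [L2] I. Losev, *On categories 𝒪 for quantized symplectic resolutions*, Compos. Math. 153 (2017).
* [L3] I. Losev, *Proof of Varagnolo–Vasserot conjecture on cyclotomic categories 𝒪*, Selecta Math. 22 (2016).
* [M] A. Molev, *Gelfand–Tsetlin bases for classical Lie algebras*, Handbook of Algebra, vol. 4 (2006).
* [NT] H. Nakajima, Y. Takayama, *Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type A*, arXiv:1606.02002.
* [R] R. Rouquier, *q-Schur algebras and complex reflection groups*, arXiv:math/0509252.
* [RSVV] R. Rouquier, P. Shan, M. Varagnolo, E. Vasserot, *Categorifications and cyclotomic rational double affine Hecke algebras*, Invent. Math. 204 (2016).
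* [SVV] P. Shan, M. Varagnolo, E. Vasserot, *Koszul duality of affine Kac–Moody algebras and cyclotomic rational double affine Hecke algebras*, Adv. Math. 262 (2014).
* [VV] M. Varagnolo, E. Vasserot, *On the decomposition matrices of the quantized Schur algebra*, Duke Math. J. 100 (1999).
* [W1] B. Webster, *On generalized category 𝒪 for a quiver variety*, arXiv:1409.4461.
* [W2] B. Webster, *Gelfand–Tsetlin modules in the Coulomb context*, arXiv:1904.05415.
* [We] A. Weekes, *Generators for Coulomb branches of quiver gauge theories*, arXiv:1903.07734.
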